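\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Hnr}{H^1_{\rm nr}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\cores}{cor}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Torsion in Sasaki--Einstein manifolds]{Two generators for the torsion in the second homology of Sasaki--Einstein manifolds}
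\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the torsion in the second homology of a positive Sasakian manifold is generated by two elements, after multiplication by an integer that depends only on the dimension.
The number two is optimal in every dimension from five on.
This extends a theorem of Koll\'ar on $5$-manifolds and obstructs Sasaki--Einstein metrics in all higher odd dimensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Manifolds in this paper are compact and connected, and varieties are complex unless a ground field is named.
A torsion abelian group has \emph{rank at most two} if each of its finite subgroups is generated by two elements.

A basic problem in Sasakian geometry is to decide which manifolds carry a Sasaki--Einstein metric, see~\cite{BG08}.
Such a metric is \emph{positive}: its basic first Chern class is represented by a positive form.
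The positive Sasakian manifolds are the smooth total spaces of negative Seifert circle bundles over Fano orbifolds.
Koll\'ar posed the problem of describing the manifolds that are Seifert bundles over Fano orbifolds,~\cite{Kol05}.
These orbifolds are unbounded in each dimension, and the torsion in the homology can be arbitrarily large.
In dimension five, Koll\'ar found that its shape is nevertheless very restricted.

\begin{introthm}[\cite{Kol05}]\label{thm:kollar}
Let $M$ be a positive Sasakian $5$-manifold with $H_1(M,\zz)=0$.
Then $\tors H_2(M,\zz)$ is one of the groups
\[
(\zz/m)^2,\quad (\zz/5)^4,\quad (\zz/4)^4,\quad (\zz/3)^4,\quad (\zz/3)^6,\quad (\zz/3)^8,\quad (\zz/2)^{2j},
\]
and all of them occur.
\end{introthm}

The case $H_1\neq 0$ is treated in~\cite{Kol09}.
In dimension five the torsion comes from branch curves of positive genus on a log del Pezzo surface, and the proof rests on the geometry of such surfaces.
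We know of no published restriction of this kind in dimension seven or more.

One might expect the number of large cyclic summands to grow with the dimension.
For Fano orbifolds it does, see Example~\ref{ex:products}.
Our main result says that for manifolds it stays at two.

\begin{introthm}\label{thm:main}
For every positive integer $d$ there is a positive integer $N=N(d)$ with the following property.
If $M$ is a positive Sasakian manifold of dimension $2d+1$, for instance a Sasaki--Einstein manifold, then
\[
N\cdot \tors H_2(M,\zz)
\]
is generated by two elements.
\end{introthm}

No assumption is made on $\pi_1(M)$.
For every $d\geq 2$, all the groups $(\zz/m)^2$ occur for Sasaki--Einstein manifolds, so two generators are needed.
All the groups $(\zz/2)^{2j}$ occur for positive Sasakian manifolds, so the multiplier $N$ cannot be traded for a subgroup of bounded index.
See Example~\ref{ex:sharp}.
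Our constant $N(d)$ is not explicit.

\subsection*{Brauer groups of cyclic type}
As in~\cite{AM72}, we view the torsion as a group of Brauer classes, here on the base $X$ of the Seifert bundle.
Since $M$ is a manifold, the isotropy groups of the base orbifold are cyclic.
It follows that, along any flag of two divisorial valuations, all the classes ramify through one monomial.
We say that such a group is \emph{of cyclic type}, see Definition~\ref{def:cyclic}.
This property is birational, so it survives the minimal model program, which the orbifold structure does not.
Theorem~\ref{thm:main} is deduced from the following statement.

\begin{introthm}\label{thm:brauer}
For every positive integer $d$ there are $\epsilon>0$ and a positive integer $N$ with the following property.
Let $X$ be a $\qq$-factorial variety of Fano type of dimension at most $d$, and let $A\subset\Br(\cc(X))$ be a finite group of cyclic type.
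Assume that there is a log canonical pair $(X,\Theta)$ with $K_X+\Theta\sim_\qq0$, such that $\Theta$ has coefficient at least $1-\epsilon$ along each prime divisor of $X$ where $A$ ramifies.
Then $NA$ is generated by two elements.
\end{introthm}

The proof passes to a Mori fibre space with bounded generic fibre.
Either $A$ descends to a variety of smaller dimension, or it is detected, up to bounded exponent, by its residue along a single horizontal divisor.
In the second case we show that this residue is controlled by an abelian variety of dimension at most one.
That is the source of the number two.

Detecting a finite group at one point, up to bounded error, is the technique behind the Jordan property in~\cite{PS16} and~\cite{BFMS22}.
Here the role of the fixed point theorem is played by the bounds of Birkar and Qu on Stein degrees,~\cite{BQ25}.
We also rely on Birkar's boundedness theorems,~\cite{Bir19,Bir21,Bir23}, and on Braun's finiteness theorem,~\cite{Bra21}.

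\subsection*{Applications}
Theorem~\ref{thm:main} has a homotopical version and a version for singularities.

\begin{introcor}\label{cor:pi2}
Let $M$ be a positive Sasakian manifold of dimension $2d+1$, or the link of an isolated klt singularity of dimension $d+1$ with a good $\cc^*$-action.
Then $N(d)\cdot\tors\pi_2(M)$ is generated by two elements.
If $\ell$ is a prime not dividing $N(d)$, then neither $\pi_2(M)$ nor $H_2(M,\zz)$ contains $(\zz/\ell)^3$.
\end{introcor}

The restriction comes from positivity, and not from the Sasakian condition alone.

\begin{introcor}\label{cor:obstruction}
In every odd dimension at least seven, there are infinitely many homotopy types of simply connected Sasakian manifolds that contain no positive Sasakian manifold.
\end{introcor}

\subsection*{Structure of the paper}
We state the results that we quote in \S\ref{sec:prelim}.
In \S\ref{sec:mori}, we study how Brauer classes descend along Mori fibre spaces.
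In \S\ref{sec:characters}, we bound the groups in which their residues lie.
Groups of cyclic type are introduced in \S\ref{sec:cyclic}, and Theorem~\ref{thm:brauer} is proved in \S\ref{sec:proof}.
In \S\ref{sec:sasaki}, we return to Sasakian manifolds.
Examples and questions are in \S\ref{sec:ex}.

\section{Preliminaries}\label{sec:prelim}

We use the terminology of~\cite{KM98,Kol13}.
All varieties have dimension at most $d$.
A quantity is \emph{bounded} if it is bounded in terms of $d$ and of the other constants fixed in the statement at hand.
A \emph{bounded multiple} is a multiple by a bounded positive integer.
We often use the following remark: if $H\to H'$ has kernel killed by $a$, and $bH'$ has rank at most two, then $abH$ has rank at most two.

\begin{definition}
A \emph{Calabi--Yau pair} is a projective lc pair $(X,B)$ with $B$ an effective $\qq$-divisor and $K_X+B\sim_\qq0$.
A projective variety $X$ is of \emph{Fano type} if $-(K_X+\Delta)$ is ample for some klt pair $(X,\Delta)$.
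A \emph{Mori fibre space} is a contraction $f\colon X\to S$ of relative Picard number one, with $X$ $\qq$-factorial and klt, $-K_X$ ample over $S$, and $\dim S<\dim X$.
\end{definition}

Varieties of Fano type are rationally connected,~\cite{Zha06}, and one can run a terminating MMP for any divisor on a $\qq$-factorial one,~\cite{BCHM}.
The Fano type property is preserved by steps of an MMP, by contractions, and by dlt modifications of Calabi--Yau pairs, see~\cite[\S2]{Bir19}.

\begin{theorem}\label{thm:quoted}
Fix $\epsilon,t\in(0,1]$ and a finite set $I\subset(0,1]\cap\qq$.
\begin{enumerate}
\item \cite[Theorem 1.1]{Bir21} The $\epsilon$-lc Fano varieties form a bounded family.
\item \cite[Theorem 1.7]{Bir19} Let $X$ be of Fano type and $(X,\Xi)$ lc, with coefficients in $I$ and $-(K_X+\Xi)$ nef.
Then there is an lc pair $(X,B)$ with $B\geq\Xi$ and $n(K_X+B)\sim0$, where $n=n(d,I)$.
\item \cite[Theorems 1.1 and 1.5]{HMX14} For coefficients in a fixed DCC set, lc thresholds satisfy the ACC, and the coefficients of numerically trivial projective lc pairs lie in a finite set.
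\item \cite[Theorem 1.1 and Corollary 1.2]{Bir23} There is $\delta=\delta(d,\epsilon)>0$ such that, for every Mori fibre space $f\colon X\to S$ with $X$ $\epsilon$-lc, the base $S$ is $\delta$-lc and $(X,\delta f^*P)$ is lc over the generic point of each prime divisor $P\subset S$.
\item \cite[Theorems 1.3 and 1.4]{BQ25} Let $f\colon X\to S$ be a contraction of quasi-projective varieties, $(X,B)$ lc with $K_X+B\sim_{\qq,S}0$, and $E$ a component of $B$ with coefficient at least $t$.
Assume that $f(E)=S$, or that $X$ is of Fano type over $S$ and $f(E)$ is a divisor.
Then the algebraic closure of $\cc(f(E))$ in $\cc(E)$ has bounded degree.
\end{enumerate}
\end{theorem}

The rounding argument in the next lemma is standard in the theory of complements, cf.~\cite{Bir19}.

\begin{lemma}\label{lem:model}
Fix a finite set $I\subset(0,1]\cap\qq$.
There are $\epsilon>0$ and $n\geq2$, depending only on $d$ and $I$, with the following property.
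Let $X$ be $\qq$-factorial of Fano type with $\dim X>0$, let $\Xi$ have coefficients in $I$, and let $(X,\Theta)$ be a Calabi--Yau pair with $\Theta\geq(1-\epsilon)\Xi$.
Then $X$ is birational to a $\frac1n$-lc variety $X'$ of Fano type that is a Mori fibre space and carries an lc pair $(X',B)$ with $n(K_{X'}+B)\sim0$.
Moreover, $B$ is at least the strict transform of $\Xi$, and the divisors of $X'$ that are exceptional over $X$ have coefficient one in $B$.
\end{lemma}

\begin{proof}
Run a $-(K_X+\Xi)$-MMP $X\dashrightarrow X_1$.
The pair $(X_1,\Theta_1)$ is Calabi--Yau, so $(X_1,(1-\epsilon)\Xi_1)$ is lc.
For $\epsilon$ small, $(X_1,\Xi_1)$ is lc by the ACC for thresholds.
If the MMP ends with a fibration, then $K_{X_1}+c\,\Xi_1$ is numerically trivial on the general fibre for some $c\in[1-\epsilon,1)$, and $\Xi_1$ is non-zero there.
For $\epsilon$ small, this contradicts Theorem~\ref{thm:quoted}(3).
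So $-(K_{X_1}+\Xi_1)$ is nef, and Theorem~\ref{thm:quoted}(2) gives a complement $B_1\geq\Xi_1$.
Its crepant transform $B_0$ on $X$ satisfies $B_0\geq\Xi$, by the negativity of the MMP.

Take a $\qq$-factorial dlt modification of $(X,B_0)$.
Its log discrepancies lie in $\frac1n\zz$, and the underlying variety is smooth at the generic point of every lc centre.
Hence that variety is $\frac1n$-lc.
An MMP for its canonical divisor ends with the required $X'$.
\end{proof}

For a contraction $f\colon X\to S$, an lc pair $(X,B)$ and a prime divisor $P\subset S$, let $t_P$ be the lc threshold of $f^*P$ with respect to $(X,B)$ over the generic point of $P$.

\begin{lemma}\label{lem:base}
Assume that $X$ is of Fano type and that $(X,B)$ is Calabi--Yau.
For every $\tau>0$ there is a Calabi--Yau pair $(S,\Theta)$ with $\Theta\geq(1-\tau)\sum_P(1-t_P)P$.
\end{lemma}

\begin{proof}
Choose a klt Calabi--Yau pair $(X,\Delta)$ and put $B_c=(1-c)B+c\Delta$ for a small rational $c>0$.
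By~\cite[Theorem 4.1 and its proof]{Amb05}, there is a klt Calabi--Yau pair $(S,\Theta)$ with $\Theta$ at least the discriminant of $(X,B_c)$.
This discriminant tends to $\sum(1-t_P)P$ as $c\to0$.
\end{proof}

Below, $k$ is the function field of a complex variety and a bar denotes base change to $\bar k$.
To use topology over $\bar k$, we fix an isomorphism $\bar k\simeq\cc$.

\begin{lemma}\label{lem:bounded}
Fix $\epsilon$, $n$ and $e$.
Let $F$ be an $\epsilon$-lc Fano variety over $k$, and $G$ a reduced divisor, possibly zero, with $-nK_F-G$ pseudo-effective.
\begin{enumerate}
\item Every dense open subset of $F$, or of a component of $G$, has a closed point of bounded degree.
\item The pair $(F,G)$ has a log resolution over $k$, an isomorphism over $F_{\rm reg}\setminus G$, whose exceptional divisors have bounded log discrepancy with respect to $F$.
Over $\bar k$, the resolution with its stratification has one of finitely many topological types.
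\item For covers of $\bar F$ of degree at most $e$ that are \'etale over $\bar F_{\rm reg}\setminus\bar G$, the first homology of a smooth projective model is one of finitely many groups.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:quoted}(1), a bounded multiple of $-K_F$ embeds $F$ and $G$ over $k$ with bounded degree.
General linear sections give (1).
The pair defines a $k$-point of a fixed complex scheme of finite type, which parametrizes such pairs.
Resolve the universal pair over the generic points of this scheme, spread out, and use Noetherian induction.
We get finitely many families with simultaneous log resolutions, and (2) follows by pulling back to the $k$-point.
After finite \'etale base changes and further stratification, the covers in (3) also form finitely many families with simultaneous resolutions.
\end{proof}

We refer to~\cite{CTS21} for Brauer groups.
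We identify the roots of unity with $\qq/\zz$.
For a field $K\supset\cc$ we put $H^1(K)=H^1(K,\qq/\zz)$, and we write $(\eta,u)\in\Br(K)$ for the cyclic class of $\eta\in H^1(K)$ and $u\in K^\times$.
A prime divisor $D$ over a variety $X$ has a residue map $\partial_D\colon\Br(\cc(X))\to H^1(\cc(D))$.
If $f\colon X\to S$ is dominant and $E$ is a component of $f^*P$ of multiplicity $\mu$ dominating $P$, then
\begin{equation}\label{eq:residue}
\partial_E(f^*\beta)=\mu\cdot(\partial_P\beta)|_{\cc(E)}.
\end{equation}
We write $\Hnr(X)=\Hnr(\cc(X))$ for the characters that are unramified at all divisorial valuations.
This group equals $H^1(\tilde X,\qq/\zz)$ for any smooth projective model $\tilde X$, so it vanishes if $X$ is rationally connected.
It is preserved by restriction and corestriction.
Each $\eta\in\Hnr(X)$ has a value $\eta|_W\in H^1(\cc(W))$ on every divisor $W$ over $X$.

\begin{lemma}\label{lem:unramified}
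Let $V$ be a variety over $k$ with a smooth closed point of degree $e$.
If the pull-back of $\chi\in H^1(k)$ to $k(V)$ is unramified, then $e\chi\in\Hnr(k)$.
\end{lemma}

\begin{proof}
The pull-back extends to a smooth projective complex model of $k(V)$.
Restrict it to the multisection defined by the closed point, and corestrict to $k$.
\end{proof}

\section{Brauer classes on Mori fibre spaces}\label{sec:mori}

In this section, we descend Brauer classes to the base of a Mori fibre space and control their ramification there.

\begin{lemma}\label{lem:generic}
Fix $\epsilon>0$.
Let $F$ be an $\epsilon$-lc Fano variety over $k$, and let $\alpha\in\Br(k(F))$ be unramified along every prime divisor of $F$.
Then a bounded multiple of $\alpha$ comes from $\Br(k)$.
\end{lemma}

\begin{proof}
Put $U=F_{\rm reg}$.
By purity, $\alpha\in\Br(U)$.
The units on $\bar U$ are constant, so the Hochschild--Serre spectral sequence gives an exact sequence
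\[
\Br(k)\to\ker\big(\Br(U)\to\Br(\bar U)\big)\to H^1(k,\Pic\bar U).
\]
The group $\Pic\bar U$ is finitely generated, as $\bar F$ is rationally connected.
Its rank and its torsion subgroup $H^1(\bar U,\qq/\zz)$ are bounded, by Lemma~\ref{lem:bounded}(2).
The Galois group acts on the free quotient through a finite group, whose order is bounded by Minkowski's theorem.
So $H^1(k,\Pic\bar U)$ has bounded exponent.

There are no non-zero regular $2$-forms on $\bar U$, by~\cite[Theorem 5.1]{GKKP11}.
Hence the second step of the Hodge filtration of $H^2(\bar U)$ vanishes, and $H^2(\bar U,\qq)$ is pure of type $(1,1)$.
It therefore comes from a smooth compactification and is spanned by divisors.
The Kummer sequence now gives $\Br(\bar U)\simeq\tors H^3(\bar U,\zz)$, which has bounded order.
\end{proof}

\begin{lemma}\label{lem:vertical}
Fix $t\in(0,1]$.
Let $f\colon X\to S$ be a Mori fibre space and $E\subset X$ a prime divisor dominating a prime divisor $P\subset S$.
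Assume that $(X,tf^*P)$ is lc over the generic point of $P$.
If $\beta\in\Br(\cc(S))$ and $\partial_E(f^*\beta)=0$, then $\partial_P\beta$ has bounded order.
\end{lemma}

\begin{proof}
We may take $t$ rational.
The multiplicity of $E$ in $f^*P$ is at most $1/t$.
Shrink $S$ around the generic point of $P$, and add to $tf^*P$ a general effective divisor that is $\qq$-linearly equivalent to $-K_X$ over $S$.
By Theorem~\ref{thm:quoted}(5), the algebraic closure of $\cc(P)$ in $\cc(E)$ has bounded degree.
This degree kills the kernel of $H^1(\cc(P))\to H^1(\cc(E))$.
We conclude by~\eqref{eq:residue}.
\end{proof}

\begin{proposition}\label{prop:eps-lc}
Fix $\epsilon>0$.
Let $X$ be a $\qq$-factorial $\epsilon$-lc variety of Fano type.
A class $\alpha\in\Br(\cc(X))$ that is unramified along every prime divisor of $X$ has bounded order.
\end{proposition}

\begin{proof}
We use induction on $\dim X$, the case of a point being trivial.
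A $K_X$-MMP preserves the hypotheses, so we may assume that there is a Mori fibre space $f\colon X\to S$.
By Lemma~\ref{lem:generic}, a bounded multiple of $\alpha$ equals $f^*\beta$.
By Theorem~\ref{thm:quoted}(4) and Lemma~\ref{lem:vertical}, $S$ is $\delta$-lc and a bounded multiple of $\beta$ is unramified along every prime divisor of $S$.
So the inductive hypothesis applies to $S$.
\end{proof}

\section{Unramified characters of Calabi--Yau pairs}\label{sec:characters}

In this section, we study the groups that will contain our residues.
First, we show that an unramified character is detected on any lc place.

\begin{lemma}\label{lem:detect}
Let $(V,B)$ be a Calabi--Yau pair and $W$ a divisor over $V$ with log discrepancy zero.
The kernel of $\Hnr(V)\to H^1(\cc(W))$ has bounded exponent.
\end{lemma}

\begin{proof}
We may assume that $W$ is a divisor on $V$.
An element of order $e$ in the kernel defines a connected $\mu_e$-cover $V'\to V$ that is \'etale in codimension one.
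The pull-back $(V',B')$ is a Calabi--Yau pair, and $\mu_e$ permutes the $e$ components over $W$ transitively.
Consider the fibration $(V'\times\Gm)/\mu_e\to\Gm/\mu_e$ with the boundary induced by $B'$.
It has a horizontal prime divisor of coefficient one whose general fibre has $e$ components.
So $e$ is bounded, by Theorem~\ref{thm:quoted}(5) in dimension $d+1$.
\end{proof}

The next lemma is known in various forms.
We include a proof of its second part.

\begin{lemma}\label{lem:albanese}
Let $(V,B)$ be a Calabi--Yau pair, and $g\colon V\dashrightarrow J$ the map to a quotient of the Albanese variety of a resolution of $V$.
Then $g$ is dominant, and it maps no prime divisor of $V$ into a subset of codimension at least two.
\end{lemma}

\begin{proof}
Dominance is~\cite[Corollary 2]{Zha05}.
After a dlt modification, $V$ has rational singularities and $g$ is a morphism.
Let $V\to Z\to J$ be its Stein factorization.
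The canonical bundle formula~\cite{FG14} reads $K_Z+B_Z+M_Z\sim_\qq0$, where $B_Z\geq0$ and the moduli part $M_{Z'}$ is nef on all high resolutions $Z'\to Z$.
As $K_Z$ is the ramification divisor over $J$, we see that $Z\to J$ is \'etale, $B_Z=0$ and $M_Z\sim_\qq0$.
The nef divisor $M_{Z'}$ is then equivalent to an exceptional divisor, so it is numerically trivial.
Hence $B_{Z'}=-K_{Z'/Z}$, which is negative along every exceptional divisor.

Suppose that a prime divisor $E\subset V$ has image of codimension at least two.
Its valuation restricts to a multiple of that of an exceptional divisor $P$ on some $Z'$.
Since $E$ has log discrepancy at most one, $t_P\leq1$.
So $B_{Z'}$ is non-negative along $P$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:covers}
Fix $e$.
Let $S$ be $\qq$-factorial of Fano type, and $L/\cc(S)$ a cyclic extension of degree at most $e$ with group $\Gamma$.
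Put $\Xi=\sum_P(1-1/e_P)P$, where $e_P$ is the ramification index over $P$.
Assume that for every $\tau>0$ there is a Calabi--Yau pair $(S,\Theta)$ with $\Theta\geq(1-\tau)\Xi$.
Let $\ell$ be any prime and $H\subset\Hnr(L)$ an $\ell$-primary subgroup on which $\Gamma$ acts through an injective character $\lambda\colon\Gamma\to\zz_\ell^\times$.
Then a bounded multiple of $H$ has rank at most two.
\end{proposition}

\begin{proof}
If $\Gamma$ is trivial, then $H=0$.
Otherwise $\dim S>0$, and we use induction on $\dim S$.
By Lemma~\ref{lem:model}, we may assume that $S$ is $\frac1n$-lc, that there is a Mori fibre space $g\colon S\to T$, and that $(S,B)$ is lc with $n(K_S+B)\sim0$ and $B\geq\Xi$.
Let $F$ be the generic fibre and $L_0$ the algebraic closure of $k=\cc(T)$ in $L$.
Let $\sigma$ generate $\Gal(L/L_0\cc(S))$, and let $j$ be its order.

Suppose that $j=1$.
Then $L$ is the function field of the rationally connected variety $F_{L_0}$, so $\Hnr(L)=\Hnr(L_0)$ by~\cite[Theorem 5.2]{Kol93}.
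Let $Q\subset T$ be a prime divisor with ramification index $e_Q$ in $L_0$, and $P$ a component of $g^*Q$ of multiplicity $\mu$.
Then $e_P=e_Q/\gcd(e_Q,\mu)$, so $t_Q\leq1/(\mu e_P)\leq1/e_Q$.
By Lemma~\ref{lem:base}, the inductive hypothesis applies to $L_0/\cc(T)$.

Suppose that $j>1$.
Let $V$ be the normalization of $\bar F$ in $L\otimes_{L_0}\bar k$, so that $V/\langle\sigma\rangle=\bar F$.
The kernel of $H\to\Hnr(V)$ consists of classes from $L_0$.
These are fixed by $\sigma$, hence killed by $\lambda(\sigma)-1$, which divides $2$ in $\zz_\ell$.
The image is killed by $\Phi_j(\sigma)$, where $\Phi_j$ is the cyclotomic polynomial.

Let $J$ be the quotient of the Albanese variety of a resolution of $V$ by the image of $\Phi_j(\sigma)$.
By Lemma~\ref{lem:bounded}(3), the divisible part of $\Hnr(V)$ has bounded index.
The ideal of $\zz[x]$ generated by $\Phi_j$ and $(x^j-1)/\Phi_j$ contains $j$.
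Hence a bounded multiple of the image of $H$ comes from $H^1(J,\qq/\zz)$, and it suffices to prove that $\dim J\leq1$.

As $B\geq\Xi$, the crepant pull-back of $B$ makes $V$ a Calabi--Yau pair.
Every non-trivial power of $\sigma$ has finitely many fixed points on $J$.
So every ramification divisor of $V\to\bar F$ maps to a point of $J$.
If $\dim J\geq2$, there is no such divisor, by Lemma~\ref{lem:albanese}.
Then $V$ is a klt Fano variety, so it is rationally connected, a contradiction.
\end{proof}

The last lemma of this section uses the Lefschetz theorem to control the boundary, as in~\cite{KX16}.

\begin{lemma}\label{lem:lefschetz}
Let $F$ be a klt Fano variety of dimension at least three and $(F,B)$ a Calabi--Yau pair with $B$ reduced.
Let $(F',\Sigma)$ be a dlt modification, and $\Sigma_i$ the components of $\Sigma$.
Let $T_i\subset H^1(\Sigma_i,\qq)$ be subspaces such that $T_i$ and $T_j$ have the same image in $H^1(V,\qq)$ for every component $V$ of $\Sigma_i\cap\Sigma_j$.
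Then all the $T_i$ vanish.
\end{lemma}

\begin{proof}
The divisor $B$ is ample and $\Sigma$ is its full preimage.
Let $U\subset F_{\rm reg}$ be the locus over which $F'\to F$ is an isomorphism.
Then $\pi_1(U)=\pi_1(F_{\rm reg})$, and this group is finite by~\cite[Theorem 2]{Bra21}.
Let $\Omega$ be a small tubular neighborhood of $B$.
As $\dim F\geq3$, we have $\pi_1(U\cap\Omega)\simeq\pi_1(U)$ by~\cite[Part II, \S1.2]{GM88}.
The preimage of $\Omega$ in $F'$ is normal, retracts onto $\Sigma$, and contains $U\cap\Omega$ as the complement of a proper analytic subset.
So $\pi_1(\Sigma)$ is finite.

The strata of $\Sigma$ are normal with rational singularities, and they are Calabi--Yau pairs by adjunction, see~\cite[Chapter 4]{Kol13}.
By Lemma~\ref{lem:detect}, the restriction maps between their groups $H^1(-,\qq)$ are injective.
Hence the images of the $T_i$ form a local system on the dual complex of $\Sigma$.
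The universal cover of this complex induces a connected finite \'etale cover $\Sigma'\to\Sigma$, and $H^1(\Sigma',\qq)=0$.

If the local system is non-zero, its sections on the universal cover give $E_2^{0,1}\neq0$ in the Mayer--Vietoris spectral sequence for the components of $\Sigma'$.
This term is pure of weight one, while $E_2^{2,0}$ has weight zero.
So it survives, and $H^1(\Sigma',\qq)\neq0$, a contradiction.
\end{proof}

\section{Groups of cyclic type}\label{sec:cyclic}

In this section, $\Lambda$ denotes a field $\kappa((s))((t))$, where $\kappa$ is any field containing $\cc$.
It has a henselian valuation with value group $\zz^2$ and residue field $\kappa$.

\begin{definition}\label{def:cyclic}
A subgroup of $\Br(\Lambda)$ is \emph{monomial} if there are integers $a,b$ such that each of its elements has the form
\begin{equation}\label{eq:monomial}
\alpha=\alpha_0+(\eta,s^at^b),\qquad\alpha_0\in\Br(\kappa),\quad\eta\in H^1(\kappa).
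\end{equation}
A finite subgroup $A\subset\Br(\cc(X))$ is \emph{of cyclic type} if there is a smooth dense open set $U\subset X$ with $A\subset\Br(U)$, such that $x^*A$ is monomial for every $\Lambda$ and every $\cc$-morphism $x\colon\Spec\Lambda\to U$.
\end{definition}

This is a birational notion, and it passes to subgroups.
We may always take $a$ and $b$ coprime.
Residues recover $a\eta$ and $b\eta$ from $\alpha$, so $\eta=\eta(\alpha)$ is then unique and additive in $\alpha$.

Let $D$ be a divisor over $X$, let $W$ be a divisor over $D$, and put $\kappa=\cc(W)$.
Completing twice gives an embedding $\cc(X)\subset\cc(D)((t))\subset\kappa((s))((t))$.
If $A$ is of cyclic type and $\alpha\in A$, then~\eqref{eq:monomial} shows that
\begin{equation}\label{eq:first}
\partial_D\alpha\in\Hnr(D)\qquad\text{and}\qquad(\partial_D\alpha)|_W=b\,\eta(\alpha).
\end{equation}
If $\partial_D\alpha=0$, then $\alpha$ has a value $\alpha|_D\in\Br(\cc(D))$, and
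\begin{equation}\label{eq:second}
\partial_W(\alpha|_D)=a\,\eta(\alpha).
\end{equation}

\begin{lemma}\label{lem:cyclic-descent}
Fix $\epsilon>0$.
Let $f\colon X\to S$ be a contraction whose generic fibre is an $\epsilon$-lc Fano variety.
Let $A'\subset\Br(\cc(S))$ be a finite group such that $f^*A'$ is of cyclic type.
Then a bounded multiple of $A'$ is of cyclic type.
\end{lemma}

\begin{proof}
Let $U\subset X$ be as in Definition~\ref{def:cyclic} for $f^*A'$.
By Lemma~\ref{lem:bounded}(1), there is a smooth dense open set $V\subset S$ with $A'\subset\Br(V)$, and a finite \'etale cover $V'\to V$ of bounded degree that maps to $U$ over $S$.
A point $x\colon\Spec\Lambda\to V$ lifts to $V'$ over an extension $\Lambda'$ of bounded degree $e$.
We can write $\Lambda'=\kappa'((s'))((t'))$, where $\kappa'$ is the algebraic closure of $\kappa$ in $\Lambda'$.

Over $\Lambda'$, the classes $\beta\in x^*A'$ have the form $\alpha_0+(\eta,u')$ for one monomial $u'$ in $s',t'$.
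The index of the value groups divides $e$.
So $u'^e$ is the product of a monomial $u$ in $s,t$, a constant in $\kappa'$, and a unit with residue one.
The last factor has roots of all orders.
Hence $e\beta_{\Lambda'}=\alpha_1+(\eta,u)$ with $\alpha_1\in\Br(\kappa')$, and
\[
e^2\beta=\cores\alpha_1+(\cores\eta,u).
\]
Corestriction from $\Lambda'$ to $\Lambda$ takes classes defined over $\kappa'$ to classes defined over $\kappa$.
Thus $e^2x^*A'$ is monomial.
\end{proof}

\section{Proof of the rank bound}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:brauer}]
Let $\epsilon$ and $n$ be given by Lemma~\ref{lem:model} for $I=\{1\}$.
We use induction on $\dim X$, the case of a point being trivial.
It suffices to bound the prime powers $q$ for which $A$ contains $(\zz/q)^3$.
So we assume that $A\simeq(\zz/q)^3$, where $q$ is a power of a prime $\ell$, and we bound $q$.
No bound below depends on $\ell$ or $q$.

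By Lemma~\ref{lem:model}, we may assume that $X$ is $\frac1n$-lc, that $f\colon X\to S$ is a Mori fibre space, and that $(X,B)$ is an lc pair with $n(K_X+B)\sim0$ such that $A$ ramifies on $X$ only along components of $\lfloor B\rfloor$.
Let $F$ be the generic fibre, defined over $k=\cc(S)$, and put $r=\dim F$.

Extend the resolution of $(F,\Supp B|_F)$ from Lemma~\ref{lem:bounded}(2) to a log resolution of $(X,B)$.
The usual MMP over $X$ turns it into a $\qq$-factorial dlt modification $(Y,B_Y)$, see~\cite[Theorem 1.34]{Kol13}.
This MMP contracts exactly the exceptional divisors with positive log discrepancy for $(X,B)$, and it is an isomorphism away from them.
Consequently:
\begin{itemize}
\item the horizontal exceptional divisors of $Y\to X$ have log discrepancy at most $C$ with respect to $(X,0)$, for a bounded integer $C\geq1$;
\item the strata of $\lfloor B_Y\rfloor$ on the geometric generic fibre are birational to strata on the resolution of $\bar F$, compatibly with inclusions.
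\end{itemize}
The group $A$ ramifies on $Y$ only along $\lfloor B_Y\rfloor$.

\medskip\noindent
\textbf{Claim 1:}
If a subgroup $A_1\simeq(\zz/q_1)^3$ of $A$ is unramified along some horizontal component of $B_Y$, then $q_1$ is bounded.

\begin{proof}[Proof of Claim 1]
Let $R\leq\lfloor B_Y\rfloor$ be the reduced ramification divisor of $A_1$ on $Y$.
The pair $(Y,R)$ is dlt, and $K_Y+R\sim_\qq-(B_Y-R)$ is not pseudo-effective over $S$.
So a $(K_Y+R)$-MMP over $S$ ends with a Mori fibre space $f'\colon X'\to S'$.
Denote the push-forwards of $R$ and $B_Y$ by $R'$ and $B'$.

We first check that the generic fibre of $f'$ is $\frac1{nC}$-lc.
Choose a general effective $\Psi\sim_{\qq,S}-K_X$ such that $(X,\Psi)$ is $\frac1n$-lc.
The boundary $(1-\frac1C)B+\frac1C\Psi$ gives a $\frac1{nC}$-lc pair that is $\qq$-linearly trivial over $S$.
By the choice of $C$, its crepant pull-back to $Y$ is effective over the generic point of $S$.
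The same then holds on $X'$, which proves the assertion.

Next, suppose that a component $D$ of $R'$ dominates $S'$.
The pair $(X',D)$ is plt and $-(K_{X'}+D)$ is ample over $S'$.
The general fibres of $D\to S'$ are connected, since they are ample divisors in varieties of dimension at least two, or have degree less than two on $\pp^1$.
By adjunction, they are of Fano type.
As $S'$ is rationally connected, so is $D$, by~\cite{GHS03}.
Then $\Hnr(D)=0$, and~\eqref{eq:first} says that $A_1$ is unramified along $D$, a contradiction.

By Lemma~\ref{lem:generic}, a bounded multiple of $A_1$ now equals $f'^*A'$ for a finite group $A'\subset\Br(\cc(S'))$.
By Lemma~\ref{lem:cyclic-descent}, after a further bounded multiple, $A'$ is of cyclic type.
Consider the thresholds $t_P$ of $(X',B')$.
If $t_P\geq\epsilon/2$, then no divisor over $P$ on $X'$ lies in $\lfloor B'\rfloor$.
So, by Lemma~\ref{lem:vertical} and after another bounded multiple, $A'$ ramifies only along divisors $P$ with $t_P<\epsilon/2$.
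Lemma~\ref{lem:base} gives a Calabi--Yau pair on $S'$ with coefficient at least $1-\epsilon$ along these divisors.
By induction, a bounded multiple of $A'$ has rank at most two.
The same follows for $A_1\simeq(\zz/q_1)^3$, so $q_1$ is bounded.
\end{proof}

For a horizontal component $D$ of $B_Y$, let $q_D$ be the exponent of $\partial_D(A)$.
Claim 1, applied to $q_DA$, shows that
\begin{equation}\label{eq:full}
q/q_D\ \text{is bounded}.
\end{equation}
We may assume that $q$ is large.
Then $A$ ramifies along every horizontal component of $B_Y$, so all of them have coefficient one.

Let $\Sigma$ be the restriction of $B_Y$ to the geometric generic fibre.
It has a bounded number of components.
If $r\geq2$, it is connected, being the preimage of an ample divisor on $\bar F$.
If $r=1$, it consists of two points.
These are conjugate over $k$, because a rational section of $f$ is rationally connected and so carries no residue.

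\medskip\noindent
\textbf{Claim 2:}
There is a bounded positive integer $N_1$ with the following properties.
Let $D$ be a horizontal component of $B_Y$, and $W$ an lc place of the Calabi--Yau pair obtained by adjunction to $D$.
\begin{enumerate}
\item If $\alpha\in A$ and $\partial_D\alpha=0$, then $N_1\partial_W(\alpha|_D)=0$.
\item If $W$ is a component of $D\cap D'$ for another component $D'$ of $\lfloor B_Y\rfloor$, then there is $c\in\zz$ such that $N_1(\partial_{D'}\alpha)|_W=c\,(\partial_D\alpha)|_W$ for all $\alpha\in A$.
\end{enumerate}

\begin{proof}[Proof of Claim 2]
Use the notation of~\eqref{eq:first}.
By~\eqref{eq:full} and Lemma~\ref{lem:detect}, the exponent of $b\,\eta(A)$ is $q$ divided by a bounded number.
Since $q\,\eta(A)=0$ and $q$ is large, the largest power of $\ell$ dividing $b$ is bounded.
Let $N_1$ be the factorial of this bound.
Then $N_1\eta$ is an integer multiple of $b\eta$, and (1) follows from~\eqref{eq:first} and~\eqref{eq:second}.

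In (2), the pair is log smooth at the generic point of $W$.
Write the completed local ring as $\kappa[[s,t]]$, with $D=\{t=0\}$ and $D'=\{s=0\}$, and use it to embed $\cc(X)$ in $\Lambda$.
By purity, $A$ is defined over $\kappa[[s,t]][1/st]$.
The Brauer group of this ring is
\[
\Br(\kappa)\oplus(H^1(\kappa),s)\oplus(H^1(\kappa),t)\oplus\qq/\zz,
\]
where the last summand consists of the symbols of $s$ and $t$.
It injects into $\Br(\Lambda)$.
So~\eqref{eq:monomial} holds over this ring, and $(\partial_{D'}\alpha)|_W=a\,\eta(\alpha)$.
\end{proof}

From now on, $D$ is a fixed horizontal component of $B$ on $X$.

\medskip\noindent
\textbf{Claim 3:}
The kernel of $\partial_D$ on $A$ has bounded exponent.

\begin{proof}[Proof of Claim 3]
Let $\alpha$ lie in the kernel.
We freely replace it by bounded multiples.
By Claim 2(2) and Lemma~\ref{lem:detect}, the vanishing of the residue passes from a horizontal component of $B_Y$ to the adjacent ones, at the cost of a bounded multiple.
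After boundedly many steps, $\alpha$ is unramified along all horizontal divisors.
By Lemma~\ref{lem:generic}, we may assume that $\alpha=f^*\beta$.

Let $G$ be a vertical component of $\lfloor B\rfloor$.
As $f$ is a Mori fibre space, $f^*P=\mu G$ for a prime divisor $P\subset S$.
Since $D$ is ample over $S$, some component $W$ of $D\cap G$ dominates $P$.
It has codimension two, because $X$ is $\qq$-factorial.
By the classification of lc surface pairs~\cite[Theorem 4.15]{KM98}, transversally to $W$ the pair $(X,B)$ is the quotient of a plane with its two axes by a cyclic group of some order $m$, acting freely outside the origin.
So $D$ and $G$ are smooth at the generic point of $W$, the divisor $W$ is an lc place on both, and $f^*P|_D$ has multiplicity $\mu/m$ along $W$.

Claim 2(1) and~\eqref{eq:residue} give $N_1\frac{\mu}{m}(\partial_P\beta)|_W=0$.
Hence
\[
N_1(\partial_G\alpha)|_W=N_1\mu\,(\partial_P\beta)|_W=0.
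\]
The character $\partial_G\alpha$ is unramified by~\eqref{eq:first}.
Lemma~\ref{lem:detect}, applied to the normalization of $G$, bounds its order independently of $G$.
Thus a bounded multiple of $\alpha$ is unramified along every prime divisor of $X$.
As $X$ is $\frac1n$-lc, Proposition~\ref{prop:eps-lc} proves the claim.
\end{proof}

\medskip\noindent
\textbf{Claim 4:}
A bounded multiple of $\partial_D(A)$ has rank at most two.

\begin{proof}[Proof of Claim 4]
Let $\Sigma_i$ be the components of $\Sigma$, with $\Sigma_1$ lying over $D$.
The residues restrict to homomorphisms $\psi_i\colon A\to\Hnr(\Sigma_i)$.

Suppose first that $r=2$ and some $\Sigma_i$ is not rational.
By adjunction and connectedness, $\Sigma$ is a smooth curve of genus one, so $\Hnr(\Sigma)\simeq(\qq/\zz)^2$.
The kernel of $\Hnr(D)\to\Hnr(\Sigma)$ consists of classes from $H^1(k)$.
It has bounded exponent, by Lemmas~\ref{lem:bounded}(1) and~\ref{lem:unramified} and because $\Hnr(k)=0$.
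This settles the case.

In all other cases we show that the groups $\psi_i(A)$ have bounded exponent.
For $r\leq2$ they vanish, so let $r\geq3$.
Put $T_i^0=H^1(\Sigma_i,\qq)$, and define
\[
T_i^{m+1}=\{x\in T_i^m:\ x|_V\in T_j^m|_V\text{ for all $j$ and all components $V$ of $\Sigma_i\cap\Sigma_j$}\}.
\]
These spaces can be computed on the smooth models of the strata.
By Lemma~\ref{lem:bounded}(2), there are only finitely many possibilities for the integral cohomology of those models together with the restriction maps.
So the sequence stabilizes after boundedly many steps, and the limit is zero by Lemma~\ref{lem:lefschetz}.

We prove by induction on $m$ that a bounded multiple of $\psi_i(A)$ lies in the image $[T_i^m]$ of $T_i^m$ in $\Hnr(\Sigma_i)$.
For $m=0$, this image has bounded index.
Assume the statement for $m$.
By Claim 2(2), a bounded multiple of $\psi_i(A)$ lies in
\[
\{y\in[T_i^m]:\ y|_V\in[T_j^m]|_V\text{ for all $j$ and $V$}\}.
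\]
This group contains $[T_i^{m+1}]$ with finite index, and the index is bounded by the same finiteness.
This completes the induction.

Replacing $A$ by a bounded multiple, we may now assume that all $\psi_i$ vanish.
Let $k'/k$ be a Galois extension of bounded degree over which all strata of $\Sigma$ are defined, and let $\Gamma$ be its group.
Over $k'$, the residue along $\Sigma_i$ is the pull-back of a unique class $\varphi_i(\alpha)\in H^1(k')$.
We have $\gamma\varphi_i=\varphi_{\gamma i}$ for $\gamma\in\Gamma$.
By Lemmas~\ref{lem:bounded}(1) and~\ref{lem:unramified}, we may assume that $\varphi_1(A)\subset\Hnr(k')$.
The kernel of $\partial_D(A)\to\varphi_1(A)$ is killed by $|\Gamma|$.
So it suffices to treat $\varphi_1(A)$, and we may assume that its exponent is large.

The group $\Gamma$ acts by scalars on a bounded multiple $H$ of $\varphi_1(A)$.
If $r=1$, take $k'=\cc(D)$; the involution acts by $-1$, since corestriction takes values in $\Hnr(k)=0$.
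If $r\geq2$, apply Claim 2(2) along chains of components of $\Sigma$.
This gives a bounded $N_2$ and integers $c_\gamma$ with $N_2\gamma\varphi_1=c_\gamma\varphi_1$.
Comparing exponents, $c_\gamma$ and $N_2$ have the same $\ell$-adic valuation.
So $\gamma$ acts on $N_2\varphi_1(A)$ by a scalar.

These scalars have order dividing $|\Gamma|$.
After replacing $H$ by $|\Gamma|H$, they come from a character $\lambda\colon\Gamma\to\zz_\ell^\times$.
Let $L$ be the fixed field of $\ker\lambda$, a cyclic extension of $k$.
The stabilizer of $\Sigma_1$ acts trivially on $H$, so $L\subset\cc(D)$.
Let $P\subset S$ have ramification index $e_P$ in $L$.
On the normalization of $D$, the components of $f^*P$ that dominate $P$ have multiplicity divisible by $e_P$.
By adjunction, the threshold of $(X,B)$ satisfies $t_P\leq1/e_P$.

By Lemma~\ref{lem:base}, Proposition~\ref{prop:covers} applies to $\cores_{k'/L}(H)\subset\Hnr(L)$.
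The kernel of corestriction on $H$ is killed by $[k':L]$, because $\Gal(k'/L)$ acts trivially on $H$.
The claim follows.
\end{proof}

By Claims 3 and 4, a bounded multiple of $A\simeq(\zz/q)^3$ has rank at most two.
Therefore $q$ is bounded.
\end{proof}

\section{Sasakian manifolds}\label{sec:sasaki}

In this section, we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:pi2}.

Let $M$ be a positive Sasakian manifold of dimension $2d+1$.
A small perturbation of the Reeb field makes the structure quasi-regular and keeps it positive.
We then have the following description, see~\cite[Chapters 7 and 8]{BG08} and~\cite{Kol05}.
There is a positively graded normal domain $R$ of finite type whose punctured spectrum $Z=\Spec R\setminus\{0\}$ is smooth, has an effective $\Gm$-action, and retracts onto $M$.
The orbifold $\cX=[Z/\Gm]$ has coarse space $X=\operatorname{Proj}R$, which has quotient singularities.
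If $m_D$ is the order of the isotropy group along a prime divisor $D$, and $\Delta=\sum(1-1/m_D)D$, then $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is ample.
In particular, $X$ is simply connected,~\cite{Tak00}.

\begin{lemma}\label{lem:gysin}
For every quasi-regular Sasakian manifold $M$ whose coarse base $X$ is simply connected, $\tors H_2(M,\zz)\simeq\tors H^3(\cX,\zz)$.
\end{lemma}

\begin{proof}
The left-hand side is isomorphic to $\tors H^3(M,\zz)$.
As $H^1(\cX,\zz)=0$, the Gysin sequence reads
\[
0\to H^3(\cX,\zz)\to H^3(M,\zz)\to H^2(\cX,\zz)\xrightarrow{\cup c}H^4(\cX,\zz).
\]
It suffices to show that a torsion class $\chi$ with $\chi\cup c=0$ vanishes.
Such a class is a character of the orbifold fundamental group.
On each isotropy group $\mu_m$, the Euler class $c$ generates $H^2(B\mu_m,\zz)$, so cup product with $c$ is injective there in degree two.
Hence $\chi$ is trivial on all isotropy groups, and it factors through $\pi_1(X)=1$.
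\end{proof}

\begin{proposition}\label{prop:seifert}
The group $\tors H^3(\cX,\zz)$ is isomorphic to a subgroup $A\subset\Br(\cc(X))$ of cyclic type, with $m_D\partial_D(A)=0$ for every prime divisor $D\subset X$.
\end{proposition}

\begin{proof}
Since $H^2(X,\mathcal O_X)=0$, the space $H^2(\cX,\qq)=H^2(X,\qq)$ is spanned by line bundles.
Let $A=H^2(\cX,\Gm)$.
This group is torsion and injects into $\Br(\cc(X))$, by~\cite[Proposition 2.5]{AM20}.
The Kummer sequence gives
\[
A=H^2(\cX,\qq/\zz)/(\Pic\cX\otimes\qq/\zz)\simeq\tors H^3(\cX,\zz).
\]
The divisor of $Z$ over $D$ has multiplicity $m_D$ and geometrically irreducible generic fibre.
As $A$ is unramified on $Z$, equation~\eqref{eq:residue} gives $m_D\partial_D(A)=0$.

Let $U\subset X$ be the locus of trivial isotropy, and let $x\colon\Spec\Lambda\to U$ be a point.
By Hilbert's Theorem 90, it lifts to $y\in Z(\Lambda)$.
Let $\nu$ be the $\zz^2$-valued valuation of $\Lambda$, and let $z_i$ be homogeneous generators of $R$ of degrees $w_i>0$.
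Put
\[
\gamma=\min_i\nu(z_i(y))/w_i\in\qq^2.
\]
Let $m$ be the order of $\gamma$ modulo $\zz^2$, and $u$ the monomial with $\nu(u)=m\gamma$.
The extension $\Lambda(u^{1/m})$ is totally ramified with group $\mu_m$.
Its valuation ring $O$ is henselian with residue field $\kappa$.

The point $u^{-1/m}\cdot y$ has coordinates in $O$, and one of them is a unit.
So it defines a $\mu_m$-equivariant morphism $\Spec O\to Z$, and $x$ factors as
\[
\Spec\Lambda\to[\Spec O/\mu_m]\to\cX.
\]
Since $H^2(\mu_m,\qq/\zz)=0$, the second cohomology of the middle term is
\[
H^2(\Gal_\kappa\times\mu_m,\qq/\zz)=\Br(\kappa)\oplus H^1(\kappa,\zz/m).
\]
The second summand pulls back to the classes $(\eta,u)$.
Thus $x^*A$ is monomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:gysin}, $\tors H_2(M,\zz)$ is isomorphic to the group $A$ of Proposition~\ref{prop:seifert}.
Let $\epsilon$ be as in Theorem~\ref{thm:brauer}, and put $N_0=\lceil1/\epsilon\rceil!$.
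The group $N_0A$ ramifies only along divisors with $m_D>1/\epsilon$.
These have coefficient greater than $1-\epsilon$ in $\Delta$.
Adding to $\Delta$ a general effective divisor that is $\qq$-linearly equivalent to $-(K_X+\Delta)$ gives a Calabi--Yau pair.
So Theorem~\ref{thm:brauer} applies to $N_0A$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pi2}]
A link as in the statement is a Seifert bundle over a Fano orbifold, so it is positive Sasakian.
A positive Sasakian manifold has a metric of positive Ricci curvature,~\cite{BG08}.
Hence its universal cover $\tilde M$ is compact, and it is again positive Sasakian.
Apply Theorem~\ref{thm:main} to $M$ and to $\tilde M$, and use $\pi_2(M)=H_2(\tilde M,\zz)$.
\end{proof}

\section{Examples and questions}\label{sec:ex}

For a smooth plane curve $C$ of genus $g$, let $\cX(C,m)$ be the orbifold $(\pp^2,(1-\frac1m)C)$.
The Leray spectral sequence over $\pp^2$ gives
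\[
H^3(\cX(C,m),\zz)\simeq H^1(C,\zz/m)\simeq(\zz/m)^{2g}.
\]
Taking a product with a projective space does not change this group.

\begin{example}\label{ex:sharp}
Let $C$ be a cubic and $d\geq2$.
The Fano orbifold $\cX(C,m)$ is K\"ahler--Einstein for every $m$, see~\cite{LS14}, and hence so is $\cX(C,m)\times\pp^{d-2}$.
The isotropy groups act faithfully on the canonical bundle.
So the unit circle bundle is a Sasaki--Einstein manifold $M$ of dimension $2d+1$, see~\cite{BG08}.
By Lemma~\ref{lem:gysin}, $\tors H_2(M,\zz)\simeq(\zz/m)^2$.

Similarly, take the base orbifold of a $5$-manifold from Theorem~\ref{thm:kollar} and its product with $\pp^{d-2}$.
This realizes every group on Koll\'ar's list by a positive Sasakian manifold of dimension $2d+1$.
\end{example}

\begin{example}\label{ex:quartic}
Let $C$ be a quartic, $m$ odd and $d\geq3$.
The orbifold $\cX(C,m)\times\pp^{d-2}$ is simply connected, because $\pi_1(\pp^2\setminus C)=\zz/4$.
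The line bundle $\mathcal O(C/m)\boxtimes\mathcal O(1)$ is ample and primitive, and the isotropy groups act faithfully on it.
The circle bundle of its dual is a simply connected Sasakian manifold with $\tors H_2\simeq(\zz/m)^6$.
If $m$ does not divide $N(d)$, it is not homotopy equivalent to a positive Sasakian manifold.
This proves Corollary~\ref{cor:obstruction}.
\end{example}

\begin{example}\label{ex:products}
Let $C$ be a cubic.
The product of $j$ copies of $\cX(C,m)$ is a K\"ahler--Einstein Fano orbifold whose Brauer group contains $(\zz/m)^{2j}$.
For $j\geq2$ and $m\geq2$ it has non-cyclic isotropy groups.
So the cyclic type hypothesis cannot be dropped from Theorem~\ref{thm:brauer}.
\end{example}

We end with two questions that our argument leaves open.

\begin{question}
For $\ell$ large in terms of $d$, Theorem~\ref{thm:main} says that the $\ell$-primary torsion of $H_2(M,\zz)$ is $\zz/\ell^a\oplus\zz/\ell^b$.
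Is $a=b$, as in Theorem~\ref{thm:kollar}?
\end{question}

\begin{question}
Does Corollary~\ref{cor:pi2} hold for links of isolated klt singularities without a $\cc^*$-action?
\end{question}

\end{document}
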